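\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Liou}{\mathit{Liou}}
\newcommand{\Wein}{\mathit{Wein}}
\newcommand{\colim}{\operatorname{colim}}

\begin{document}

\title{Stable uniqueness of Lagrangian skeleta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that after one stabilization, a Weinstein structure of finite type is determined up to deformation by its symplectic form: if $V_0$ and $V_1$ are symplectomorphic, then $V_0\times T^*S^1$ and $V_1\times T^*S^1$ are Weinstein deformation equivalent. The extra factor cannot be omitted. There are no hypotheses on dimension, flexibility or the tangent bundle. The same factor suffices for families with any number of parameters. As a result, the stable space of Weinstein structures is weakly equivalent to a union of components of the stable space of Liouville structures.
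\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Weinstein structure presents a symplectic manifold as a thickening of a singular isotropic complex, its skeleton. The program begun by Nadler~\cite{N} aims to use skeleta in symplectic topology as triangulations are used in topology. This paper concerns the corresponding Hauptvermutung: must two skeleta of the same symplectic manifold be related by a deformation? We prove that they must, once both are multiplied by a circle. Section~\ref{s summary} states the results, and Section~\ref{s motivation} relates them to arboreal singularities and to earlier work. The proofs are explicit and use neither holomorphic curves nor an $h$-principle.

\subsection{Summary}\label{s summary}

We work with Weinstein manifolds of finite type, meaning completions of compact Weinstein domains. Two of them are {\em deformation equivalent} if, after a diffeomorphism, their domains are joined by a Weinstein homotopy. In terms of handle presentations, this allows isotopies of attaching spheres, handle slides, and the creation and cancellation of pairs of handles. Precise conventions are given in Section~\ref{s conventions}.

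Deformation equivalent Weinstein manifolds are symplectomorphic, by Moser's argument. Our main result is a converse. Give $T^*S^1$ its standard Weinstein structure, with one $0$-handle and one $1$-handle.

\begin{thm}\label{thm main}
Let $V_0$ and $V_1$ be Weinstein manifolds of finite type, with $m_0$ and $m_1$ critical points respectively.

If $V_0$ and $V_1$ are symplectomorphic, then $V_0\times T^*S^1$ and $V_1\times T^*S^1$ are deformation equivalent. The deformation can be chosen so that $m_1$ pairs of critical points are born, then $m_0$ pairs die, and there are no other births or deaths.
\end{thm}

Thus the two products have a common refinement, with $2m_0+2m_1$ handles, which cancels down to either one.

\begin{remark}
The theorem is false without the factor $T^*S^1$. Courte~\cite{C} found symplectomorphic Weinstein manifolds of finite type whose domains have non-diffeomorphic boundaries. By contrast, the theorem shows that the contact boundary of $V\times T^*S^1$ is a symplectic invariant of $V$.
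\end{remark}

The theorem can be restated in complex geometry. A Stein manifold has finite type if it has an exhausting strictly plurisubharmonic Morse function with finitely many critical points. Smooth affine varieties are examples. We regard such a manifold as symplectic by completing a large sublevel set.

\begin{corollary}\label{cor stein}
Let $X_0$ and $X_1$ be Stein manifolds of finite type.

If they are symplectomorphic, then large sublevel sets in $X_0\times\C^*$ and $X_1\times\C^*$ are, after a diffeomorphism, homotopic as Stein domains.
\end{corollary}

Next we turn to families. Write $S\subset T^*S^1$ for the unit disk bundle and $\sigma$ for its standard Weinstein form.

\begin{thm}\label{thm families}
Let $B$ be a compact manifold, possibly with boundary. Let $\lambda_b$, for $b\in B$, be a family of Liouville domain structures on a compact manifold $W$, each Liouville homotopic to a Weinstein structure. Suppose given a family of Lyapunov functions $\varphi_b$, for $b\in\partial B$.

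(1) There is a family of Liouville domain structures $\Lambda_{b,t}$ on $W\times S$, for $(b,t)\in B\times[0,1]$, with $\Lambda_{b,0}=\lambda_b+\sigma$, such that the product Lyapunov functions over $\partial B\times\{0\}$ extend to a family of Lyapunov functions over
$$
(\partial B\times[0,1])\cup(B\times\{1\}).
$$

(2) If $B=[0,1]$ and $\varphi_0,\varphi_1$ are Morse, the resulting path can be taken to be a Weinstein homotopy. In particular, Liouville homotopic Weinstein structures on $W$ become Weinstein homotopic on $W\times S$.
\end{thm}

Note that a single stabilization works for every $B$. Let $\Liou(W)$ be the space of Liouville domain structures on $W$ that are homotopic to Weinstein structures. Let $\Wein(W)$ be the space of such structures equipped with a Lyapunov function. Both are understood as simplicial sets of smooth families. Since there are arbitrarily many parameters, we place no restriction on the critical points of the functions.

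\begin{corollary}\label{cor spaces}
Forgetting the Lyapunov function gives a weak homotopy equivalence
$$
\colim_k \Wein(W\times S^{\times k})\longrightarrow \colim_k \Liou(W\times S^{\times k}).
$$
\end{corollary}

Both theorems come from one construction. We choose a Liouville field on $V\times T^*S^1$ that covers a vector field $v$ on the circle, and we let the Liouville form of $V$ vary around the circle. Where $v\neq 0$, the motion along the circle makes the field gradient-like, whatever is happening in $V$. Hence the form on $V$ needs to be Weinstein only over the zeros of $v$, and different zeros may carry unrelated Weinstein structures. Starting from two zeros that carry the first structure, we create two that carry the second, and then cancel the original two.

\subsection{Motivation}\label{s motivation}

Nothing in this section is needed for the proofs.

Arboreal singularities were introduced in~\cite{N} as local models for skeleta, and it was shown in~\cite{Nexp} that Legendrian singularities can be deformed to them without changing their microlocal sheaves. Starkston~\cite{St} constructed arboreal skeleta in dimension four. \'Alvarez-Gavela, Eliashberg and Nadler~\cite{AGEN} did so for all polarized Weinstein manifolds, and showed that an arboreal space determines its Weinstein thickening up to homotopy. They also proved that positive arboreal skeleta of homotopic Weinstein structures are concordant when their polarizations agree stably, and they proposed to relate such skeleta by Reidemeister moves.

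These comparisons of skeleta all start from a Weinstein homotopy. To use them in the study of symplectic manifolds, one must know how much more information a Weinstein deformation class holds than its symplectic form. This is a basic question about Weinstein manifolds, see~\cite{CE, E}. The difficulty is that the Liouville fields along a path between two Weinstein forms can have complicated recurrent dynamics. For flexible structures in dimension at least six, the $h$-principle of Cieliebak and Eliashberg~\cite{CE} supplies a Weinstein homotopy, but it says nothing about manifolds with nonzero Fukaya category. We know of no earlier result that produces a Weinstein homotopy from an arbitrary symplectomorphism, with or without the factor $T^*S^1$.

Theorem~\ref{thm main} shows that stably there is no additional information. The stabilization suits the arboreal program. It replaces a skeleton by its product with a circle, so it introduces no new types of singularity. Unlike the product with $\C$, which makes every Weinstein manifold subcritical, it retains closed exact Lagrangians, with $L$ becoming $L\times S^1$. Thus if two arboreal spaces have symplectomorphic thickenings, their products with a circle are skeleta of deformation equivalent Weinstein manifolds (see Remark~\ref{rem bott}).

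Several ideas in the proof have precedents. In topology, multiplying by a circle kills the finiteness obstruction~\cite{M} and Whitehead torsion~\cite{KS}, and our exchange of zeros is modeled on Mather's argument with mapping tori. Spreading a Liouville homotopy along an extra cotangent direction is standard, see for example~\cite{LST}. Interrupting a Liouville flow by creating pairs of zeros goes back to the box-folds of Honda and Huang~\cite{HH}. Huang~\cite{H} proposed to make certain mapping tori Weinstein in this way. Breen and Christian~\cite{BC} used folds to obtain Weinstein structures after multiplying by $\C$; see also Eliashberg, Ogawa and Yoshiyasu~\cite{EOY} for that stabilization. Those works address the existence of Weinstein structures, whereas our subject is uniqueness.

We do not settle the unstable question of whether Liouville homotopic Weinstein domains are Weinstein homotopic. Theorem~\ref{thm families} shows that any obstruction must vanish after multiplying by $T^*S^1$.

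\section{Liouville forms over the circle}

\subsection{Conventions}\label{s conventions}

Our general reference is~\cite{CE}. A {\em Liouville form} is a $1$-form $\lambda$ such that $d\lambda$ is symplectic. Its {\em Liouville field} $Z$ is defined by $i_Zd\lambda=\lambda$.

\begin{defn}
A smooth function $\varphi$ is a {\em Lyapunov function} for $\lambda$ if
\begin{equation}\label{eq lyap}
d\varphi(Z)\geq\delta\,(|Z|^2+|d\varphi|^2)
\end{equation}
for some Riemannian metric and some positive continuous function $\delta$. In a {\em family} of Lyapunov functions, we require $\varphi$ to be smooth and $\delta$ to be continuous in the parameters.
\end{defn}

The inequality gives $\delta|Z|\leq|d\varphi|$ and $\delta|d\varphi|\leq|Z|$. Hence the critical points of $\varphi$ are the zeros of $Z$, and such a point is nondegenerate for $\varphi$ exactly when it is nondegenerate for $Z$. It also follows that the Lyapunov functions for a fixed $\lambda$ form a convex set. If one of them is Morse, then all are.

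A {\em Liouville domain} is a compact manifold with a Liouville form whose field points strictly outward along the boundary. Its {\em skeleton} is the union of the complete trajectories that it contains. A {\em Weinstein domain} is a Liouville domain with a Morse Lyapunov function. A {\em Liouville homotopy} is a path of Liouville domain structures. A {\em Weinstein homotopy} is a Liouville homotopy with a family of Lyapunov functions that are Morse except for finitely many births and deaths.

\begin{remark}
One usually asks that $\varphi$ be constant on the boundary. This can always be arranged, also in compact families. Take a collar coordinate $r\leq0$ with $Z=\partial_r$, and replace $\varphi$ by $(1-\beta)\varphi+\beta\cdot(C+r)$, where $\beta(r)$ increases from $0$ to $1$ and $C$ is large.

We also allow corners, as in $W\times S$, provided $Z$ points out across every face. They can be rounded in the usual way.
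\end{remark}

A Weinstein manifold $V$ {\em of finite type} is the completion of a Weinstein domain, with the Lyapunov function extended over the cylindrical end without critical points. In $V$, the backward trajectories of a compact set stay in a compact set. A point has bounded forward trajectory exactly when it lies in the skeleton. We call any Liouville domain in $V$ that contains the skeleton a {\em defining domain}. Any two defining domains are isotopic along the flow. We say that $V_0$ and $V_1$ are {\em deformation equivalent} if their defining domains are Weinstein homotopic after a diffeomorphism.

We will use two standard consequences of Moser's argument.

\begin{enumerate}
\item[(M1)] Symplectomorphic Liouville manifolds of finite type are exact symplectomorphic \cite[Lemma 11.2]{CE}.
\item[(M2)] If $\lambda_0,\lambda_1$ are Liouville homotopic structures on a domain, there is a diffeomorphism $h$ of the completions such that $h^*\lambda_1-\lambda_0$ is the differential of a compactly supported function \cite[Proposition 11.8 and its proof]{CE}.
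\end{enumerate}

\subsection{Suspension construction}

Let $S^1=\R/\Z$, and let $(p,\theta)$ be the coordinates on $T^*S^1=\R\times S^1$. Fix a manifold $M$ with a Liouville form $\lambda$.

\begin{defn}
Let $v:S^1\to\R$ be a function with $|v'|\leq1/2$, and let $G:M\times S^1\to\R$ be any smooth function.

The associated {\em suspension} is the Liouville form on $M\times T^*S^1$ given by
$$
\Lambda(v,G)=\lambda+p\,d\theta+d(G-pv).
$$
Its {\em slice} at $\theta\in S^1$ is the Liouville form $\lambda^\theta=\lambda+dG(\cdot,\theta)$ on $M$. We write $Z^\theta$ for the Liouville field of the slice.
\end{defn}

The symplectic form is $d\lambda+dp\wedge d\theta$ for all $v$ and $G$. Expanding the definition gives
$$
\Lambda(v,G)=\lambda^\theta+\big((1-v')p+\partial_\theta G\big)\,d\theta-v\,dp.
$$
Hence the Liouville field of the suspension is
\begin{equation}\label{eq field}
Z=Z^\theta+v\,\partial_\theta+\big((1-v')p+\partial_\theta G\big)\,\partial_p.
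\end{equation}
In particular, the angle obeys the equation $\dot\theta=v(\theta)$, which does not involve the other variables.

\subsection{Lyapunov functions}

Suppose $v$ takes both signs. Then there is a positive function $g$ on $S^1$ with $\int gv\,d\theta=0$, and so there is a function $\ell:S^1\to\R$ with
$$
\ell'=gv,\qquad \ell(0)=0.
$$
We can choose $g$, and hence $\ell$, to depend smoothly on parameters. Locally, take the appropriate convex combination of two fixed positive functions whose integrals against $v$ have opposite signs. Then patch by a partition of unity on the parameter space.

The following proposition is the key point. It imposes no condition on the slices away from the zeros of $v$.

\begin{prop}\label{prop lyap}
Let $\lambda$, $v$, $G$, and a function $\varphi:M\times S^1\to\R$ depend smoothly on a parameter ranging over a compact subset $P$ of a manifold. Suppose that:
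\begin{enumerate}
\item For each parameter, $v$ takes both signs.
\item Over a neighborhood of the set $\{v=0\}\subset P\times S^1$, we have $\partial_\theta G=\partial_\theta\varphi=0$, and the functions $\varphi(\cdot,\theta)$ form a family of Lyapunov functions for the slices $\lambda^\theta$.
\end{enumerate}

Then for every compact set $E\subset M\times T^*S^1$ and every sufficiently large constant $K$, the functions
\begin{equation}\label{eq Phi}
\Phi=\varphi+\tfrac12p^2+K\ell
\end{equation}
form a family of Lyapunov functions for $\Lambda(v,G)$ on $E$.
\end{prop}

\begin{proof}
Let $N\subset P\times S^1$ be a compact neighborhood of $\{v=0\}$ over which (2) holds. Write $d_M$ for the differential along $M$. Over $N$, formula~\eqref{eq field} gives
$$
Z=Z^\theta+v\,\partial_\theta+(1-v')p\,\partial_p,
\qquad
d\Phi=d_M\varphi+Kgv\,d\theta+p\,dp.
$$
By compactness, there is a constant $\delta>0$ such that, at points of $E$ over $N$,
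$$
d\Phi(Z)\geq\delta\,(|Z^\theta|^2+|d_M\varphi|^2)+Kgv^2+\tfrac12p^2.
$$
For any fixed $K>0$, the right side dominates a positive multiple of $|Z|^2+|d\Phi|^2$.

Outside $N$, the function $gv^2$ has a positive lower bound. The derivative of $\varphi+\frac12p^2$ along $Z$ is bounded on $E$, independently of $K$. Thus for large $K$, we have $d\Phi(Z)\geq1$ at all points of $E$ not over $N$. Since $Z$ and $d\Phi$ are bounded on $E$, inequality~\eqref{eq lyap} holds there as well.
\end{proof}

\begin{remark}\label{rem crit}
The critical points of $\Phi$ in $E$ are the points $(x,0,\theta)$ with $v(\theta)=0$ and $x$ critical for $\varphi(\cdot,\theta)$. Near such a point, the three terms of~\eqref{eq Phi} depend on separate variables. Hence when $\varphi(\cdot,\theta)$ is Morse, the only degeneracies of $\Phi$ are those of $\ell$.
\end{remark}

\begin{example}
Let $M$ be a point, and let $v$ have exactly two zeros, both simple. Then
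$$
\sigma=p\,d\theta-d(pv),
$$
with Lyapunov function $\frac12p^2+\ell$, is the {\em standard} Weinstein structure on $T^*S^1$. Its skeleton is the zero section, and $S=\{|p|\leq1\}$ is a defining domain. Any two choices of $v$ are joined by a path of such choices, so the choice will not matter.

For general $M$ and the same $v$, the suspension $\Lambda(v,0)$ is the product form $\lambda+\sigma$.
\end{example}

\subsection{Gates}\label{s gates}

We will only need the following functions $v$.

Fix disjoint closed arcs $I_0,\ldots,I_r\subset S^1$. For each $j$, choose a function $w_j:S^1\to[0,1]$ supported in the interior of $I_j$. We require that its only critical point in $\{w_j>0\}$ be a nondegenerate maximum with value $1$.

\begin{defn}
For $a=(a_0,\ldots,a_r)\in[0,2]^{r+1}$, set
$$
v_a=c\,\Big(1-\sum_j a_jw_j\Big).
$$
Here $c>0$ is a fixed constant, small enough that $|v_a'|\leq1/2$ for all $a$.

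We call the arc $I_j$ a {\em gate}. It is {\em open} if $a_j<1$ and {\em closed} if $a_j>1$.
\end{defn}

The function $v_a$ equals $c$ outside the gates and is positive on each open gate. It has exactly two zeros, both simple, in each closed gate. Thus it takes both signs as soon as one gate is closed.

Suppose one gate stays closed while the coefficient $a_j$ of another crosses the value $1$ with nonzero speed. Since $\ell'=gv_a$ and the maximum of $w_j$ is nondegenerate, $\ell$ undergoes an ordinary birth or death in $I_j$.

\section{Symplectomorphisms}

In this section we prove Theorem~\ref{thm main}. A symplectomorphism need not respect the Liouville fields at infinity, so the suspensions that we use may have incomplete flows. We begin with a way to extract compact domains from them.

\subsection{Trapping regions}

\begin{lemma}\label{lem trap}
Let $\Lambda_t$, for $t\in[0,1]$, be a family of Liouville forms on a manifold without boundary, and let $D\subset E$ be compact subsets. Write $C_t$ for the union of the complete trajectories of $\Lambda_t$ that are contained in $E$. Suppose that for every $t$:
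\begin{enumerate}
\item Every backward trajectory starting in $D$ stays in $E$.
\item $C_t$ lies in the interior of $D$.
\end{enumerate}

Then there is a smoothly varying family of domains $W_t\subset D$ such that $(W_t,\Lambda_t)$ is a Liouville domain with skeleton $C_t$.
\end{lemma}

\begin{proof}
Write $Z_t$ for the Liouville field and $\psi_t^s$ for its flow. The union of the sets $C_t$ is closed, hence compact. By (2), we can choose a smooth function $f\geq0$ that vanishes near this union and is positive on the frontier of $D$.

We claim there is $T>0$ such that $f(\psi_t^{-T}(y))=0$ for all $t$ and all $y\in D$. Otherwise there are points $\psi_{t_k}^{-s_k}(y_k)$ in the support of $f$, with $y_k\in D$ and $s_k\to\infty$. By (1), their trajectories lie in $E$ for all times in $(-\infty,s_k]$. A limit point then lies both in some $C_t$ and in the support of $f$, which is impossible.

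For $y\in D$, define
$$
F_t(y)=\int_0^Te^s\,f(\psi_t^{-s}(y))\,ds.
$$
This function vanishes on $C_t$ and is positive on the frontier of $D$. In the interior of $D$, integration by parts and the claim give
$$
dF_t(Z_t)=F_t+f.
$$
Choose $\epsilon>0$ smaller than all values of the functions $F_t$ on the frontier of $D$, and set $W_t=\{F_t\leq\epsilon\}$. This is a compact subset of the interior of $D$. Along its boundary, $dF_t(Z_t)\geq\epsilon$. Hence the $W_t$ form a smooth family of Liouville domains. Since $C_t\subset W_t\subset E$, the skeleton of $W_t$ is $C_t$.
\end{proof}

\subsection{Exchange of gates}

Let $V_0$ and $V_1$ be as in Theorem~\ref{thm main}. By (M1), we may regard them as one manifold $V$ with two Liouville forms
$$
\lambda_0,\qquad \lambda_1=\lambda_0+dH.
$$
We assume nothing about the growth of $H$. For $j=0,1$, write $Z_j$ for the Liouville field, $\varphi_j$ for the Morse Lyapunov function, and $\Sk_j$ for the skeleton.

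Use the two gates
$$
I_0=[-\tfrac18,\tfrac18],\qquad I_1=[\tfrac38,\tfrac58].
$$
Let $\tau\in(0,1/2)$ be a small number, to be fixed below. Choose a smooth nondecreasing function $\kappa:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[\tau,\infty)$. For $u\in[-1,2]$, set
$$
\chi_u(\theta)=\kappa(u-\cos2\pi\theta).
$$
Thus $\chi_{-1}=0$ and $\chi_2=1$. Moreover, $\chi_u=0$ near $I_0$ when $u\leq0$, and $\chi_u=1$ near $I_1$ when $u\geq0$.

\begin{defn}
The {\em exchange path} is the path of suspensions $\Lambda(v_a,\chi_uH)$ of $\lambda_0$ made of the following four segments:
\begin{enumerate}
\item With $a=(2,0)$, increase $u$ from $-1$ to $0$.
\item With $u=0$, move $a$ linearly from $(2,0)$ to $(2,2)$.
\item With $u=0$, move $a$ linearly from $(2,2)$ to $(0,2)$.
\item With $a=(0,2)$, increase $u$ from $0$ to $2$.
\end{enumerate}
We parameterize it smoothly by $t\in[0,1]$, coming to rest only at the ends of the segments, and denote it by $\Lambda_t$.
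\end{defn}

The path starts at the product form of $V_0\times T^*S^1$ and ends at that of $V_1\times T^*S^1$. It has the following two properties at all times:
\begin{enumerate}
\item[(a)] At least one gate is closed.
\item[(b)] If $a_j\neq0$, then $\chi_u=j$ near $I_j$. In particular, the slices there equal $\lambda_j$.
\end{enumerate}

The set $\{u-\tau\leq\cos2\pi\theta\leq u\}$ meets each of the half circles $[0,\frac12]$ and $[\frac12,1]$ in an arc, possibly empty. We call these two arcs the {\em ramps}. Their lengths tend to zero with $\tau$, uniformly in $u$. On each ramp, $\chi_u$ is monotone and $v_a=c$. Off the ramps, $\chi_u$ is locally constant with value $0$ or $1$.

\begin{prop}\label{prop bound}
For $\tau$ sufficiently small, there are compact sets $D\subset E\subset V\times T^*S^1$ for which the exchange path satisfies the hypotheses of Lemma~\ref{lem trap}. They contain the skeleta of both product forms.
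\end{prop}

\begin{proof}
Write points as $(x,p,\theta)\in V\times\R\times S^1$. By a {\em step}, we mean a piece of a backward trajectory whose angle first stays off the ramps and then stays on one ramp. Either part may be empty.

By (a), the function $v_a$ has a zero, and this zero is off the ramps. The angle of a trajectory is monotone and cannot cross a zero of $v_a$. It therefore passes over each ramp at most once. Hence every backward trajectory consists of at most three steps.

Given a compact set $A\subset V\times\R$, we define a larger compact set $A^+$ as follows. Choose a compact set $Q\subset V$ containing the backward trajectories, under both $Z_0$ and $Z_1$, of the projection of $A$. Choose a compact neighborhood $Q'$ of $Q$, and a bound $R$ for $|p|$ on $A$. Set
$$
A^+=Q'\times\big\{\,|p|\leq R+c^{-1}\max\nolimits_{Q'}|H|\,\big\}.
$$
Note that $A^+$ does not depend on $\tau$.

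We claim that if $\tau$ is small enough, depending on $A$, then every step starting in $A\times S^1$ stays in $A^+\times S^1$.

First consider the part of the step off the ramps. By~\eqref{eq field}, the point $x$ follows one of the two fields $-Z_0$ and $-Z_1$, so it stays in $Q$. Since $1-v_a'>0$, the value of $|p|$ does not increase.

Next consider the part on a ramp. In backward time, the equations are
$$
\dot x=-(1-\chi_u)Z_0-\chi_uZ_1,\qquad \dot\theta=-c,\qquad \dot p=-p-\chi_u'\,H(x).
$$
The time spent on the ramp is at most its length divided by $c$. The speed of $x$ within $Q'$ is bounded independently of $\tau$. So for small $\tau$, the point $x$ cannot leave $Q'$. Since $\chi_u$ is monotone on the ramp with values in $[0,1]$, the integral of $|\chi_u'|$ with respect to time is at most $c^{-1}$. Thus $|p|$ increases by at most $c^{-1}\max_{Q'}|H|$. This proves the claim.

Now set $A_0=(\Sk_0\cup\Sk_1)\times\{0\}$. Choose a compact set $A_1$ whose interior contains $A_0^{+++}$, and put
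$$
D=A_1\times S^1,\qquad E=A_1^{+++}\times S^1.
$$
Fix $\tau$ small enough for the six applications of the claim involved. Then every backward trajectory starting in $D$ stays in $E$, which is the first hypothesis.

For the second, consider a complete trajectory contained in $E$. In forward time, its angle converges to a zero of $v_a$ in some gate $I_j$. From some time on, (b) shows that $x$ follows $Z_j$ and that $\dot p=(1-v_a')p$. Both $x$ and $p$ stay bounded, and $1-v_a'\geq1/2$. Hence from that time on, we have $x\in\Sk_j$ and $p=0$, so the trajectory lies in $A_0\times S^1$. Following it backward, we find that all of it lies in $A_0^{+++}\times S^1$, which is in the interior of $D$.
\end{proof}

\subsection{Comparison}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Proposition~\ref{prop bound} and Lemma~\ref{lem trap} give a smooth family of Liouville domains $(W_t,\Lambda_t)$ inside $E$. The domains $W_0$ and $W_1$ contain the skeleta of the respective product forms. So they are defining domains for $V_0\times T^*S^1$ and $V_1\times T^*S^1$.

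On $V\times S^1$, take the fixed function
$$
\varphi=(1-\chi_0)\,\varphi_0+\chi_0\,\varphi_1.
$$
It equals $\varphi_j$ near $I_j$. Properties (a) and (b) of the exchange path give the two hypotheses of Proposition~\ref{prop lyap}. We obtain a family of Lyapunov functions $\Phi_t$ on $E$, and hence on the domains $W_t$.

By Remark~\ref{rem crit} and Section~\ref{s gates}, the functions $\Phi_t$ are Morse except at two times. In the second segment, when $a_1=1$, one pair of critical points is born for each critical point of $\varphi_1$. In the third segment, when $a_0=1$, one pair dies for each critical point of $\varphi_0$. All of these points are zeros of the Liouville field lying in $A_0\times S^1$, so they belong to $W_t$.

At each end of the path, join $\Phi_t$ linearly to the product Lyapunov function. This passes only through Morse Lyapunov functions. Finally, identify the domains $W_t$ by an isotopy. The result is the required Weinstein homotopy.
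\end{proof}

\begin{remark}\label{rem bott}
The Morse condition on $\varphi_0$ and $\varphi_1$ was used only to describe the critical points of $\Phi_t$. The same proof gives a path of Liouville domains with Lyapunov functions for arbitrary Lyapunov functions $\varphi_0,\varphi_1$. This includes the Morse--Bott structures used in the study of arboreal skeleta. In every case, the skeleta at the two ends are exactly $\Sk_0\times S^1$ and $\Sk_1\times S^1$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor stein}]
The Weinstein manifold underlying $\C^*$ is $T^*S^1$, and a sum of plurisubharmonic functions induces the product Weinstein structure. By Theorem~\ref{thm main}, large sublevel sets in $X_0\times\C^*$ and $X_1\times\C^*$ are Weinstein homotopic after a diffeomorphism. Now apply the theorem of Cieliebak and Eliashberg that two Stein domain structures with homotopic Weinstein structures are Stein homotopic \cite[Chapter 15]{CE}.
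\end{proof}

\section{Families}

For Theorem~\ref{thm families}, we use one gate for each member of an open cover of the parameter space. The functions $G$ will vanish near the boundary of $W$, so no trapping argument is needed.

\subsection{Local structures}

\begin{lemma}\label{lem local}
Let $\lambda_b$ be as in Theorem~\ref{thm families}, and fix $b_0\in B$.

There is a function $H$ on $W$, vanishing near $\partial W$, such that the forms $\lambda_b+dH$ admit a family of Morse Lyapunov functions for $b$ near $b_0$.
\end{lemma}

\begin{proof}
By (M2), there is a compactly supported function $H'$ on the completion of $(W,\lambda_{b_0})$ such that $\lambda_{b_0}+dH'$ has a Morse Lyapunov function. Let $\psi^s$ be the Liouville flow of $\lambda_{b_0}$. Then the form
$$
e^{-s}(\psi^s)^*(\lambda_{b_0}+dH')=\lambda_{b_0}+d(e^{-s}H'\circ\psi^s)
$$
also has a Morse Lyapunov function, say $\varphi$. For large $s$, the function $H=e^{-s}H'\circ\psi^s$ is supported in the interior of $W$.

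Let $Y_b$ be the Liouville field of $\lambda_b+dH$. The zeros of $Y_{b_0}$ are nondegenerate and lie in the interior of $W$, so they persist for nearby $b$ and vary smoothly. Choose a family of diffeomorphisms $h_b$ of $W$, with $h_{b_0}$ the identity, such that $h_b$ takes the zeros of $Y_b$ to those of $Y_{b_0}$. The difference $(h_b)_*Y_b-Y_{b_0}$ is $C^1$-small and vanishes at the zeros of $Y_{b_0}$. Its norm is therefore at most $\epsilon|Y_{b_0}|$, where $\epsilon\to0$ as $b\to b_0$. It follows from~\eqref{eq lyap} that the functions $\varphi\circ h_b$ form a family of Lyapunov functions for $b$ near $b_0$.
\end{proof}

\subsection{Assembly}

\begin{proof}[Proof of Theorem~\ref{thm families}]
Reparameterize a collar of $\partial B$ so that $\lambda_b$ is constant along the collar lines near $\partial B$. This changes the family by a homotopy fixed over $\partial B$. The given Lyapunov functions then extend to a family $\varphi^0_b$ over an open neighborhood $U_0$ of $\partial B$. Set $H^0=0$. If $\partial B$ is empty, take $U_0$ empty.

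By Lemma~\ref{lem local}, there are open sets $U_1,\ldots,U_r$, disjoint from $\partial B$, which together with $U_0$ cover $B$ and carry the following data. For each $j\geq 1$, we have a function $H^j$ on $W$ vanishing near $\partial W$, and a family of Morse Lyapunov functions $\varphi^j_b$ for the forms $\lambda_b+dH^j$, for $b\in U_j$.

Choose smooth functions $a_j:B\to[0,2]$, with $a_j$ supported in $U_j$, such that
$$
\max_ja_j>1\ \text{ on }B,\qquad a_0=2\ \text{ on }\partial B.
$$
Write $a(b)=(a_0(b),\ldots,a_r(b))$ and $e=(2,0,\ldots,0)$, so that $a(b)=e$ on $\partial B$. Multiply $\varphi^j_b$ by a cutoff function of $b$ that is supported in $U_j$ and equals $1$ near the support of $a_j$. It is then defined for all $b\in B$.

Take gates $I_0,\ldots,I_r$. Choose functions $\eta_j$ on $S^1$ such that $\eta_j=1$ near $I_j$ and $\eta_j=0$ near the other gates. On $W\times S^1$, set
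$$
G=\sum_j\eta_jH^j,\qquad \tilde\varphi_b=\sum_j\eta_j\varphi^j_b.
$$

We make two preliminary adjustments. First, multiply all the forms $\lambda_b$ and functions $H^j$ by one small positive constant, so that $|\partial_\theta G|<1/2$. This does not change any Liouville field on $W$. Second, deform the function $v$ that defines $\sigma$ to $v_e$. Both adjustments are realized by homotopies through product structures, which have product Lyapunov functions over $\partial B$.

For every $a$ and every $s\in[0,1]$, the suspension $\Lambda(v_a,sG)$ of $\lambda_b$ now makes $W\times S$ a Liouville domain. Indeed, near $\partial W$, the $W$-component of~\eqref{eq field} is the Liouville field of $\lambda_b$. Along $p=\pm1$, the $p$-component points outward because $1-v_a'\geq1/2$.

Starting from the product family $\Lambda(v_e,0)$, perform two homotopies in succession:
\begin{enumerate}
\item[(i)] $\Lambda(v_e,sG)$, for $s\in[0,1]$.
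\item[(ii)] $\Lambda(v_{(1-s)e+sa(b)},G)$, for $s\in[0,1]$.
\end{enumerate}
Let $P$ be the compact set of parameters at which either $b\in\partial B$ or the second homotopy has reached its end. We check the hypotheses of Proposition~\ref{prop lyap} over $P$, with the functions $\tilde\varphi_b$.

Over $\partial B$, we have $v=v_e$ at all times. Its zeros lie in the closed gate $I_0$. Near that gate, $G=0$ and $\tilde\varphi_b$ is the given Lyapunov function for $\lambda_b$.

At the end of (ii), some gate is closed for each $b$. If $v_{a(b)}$ has a zero in $I_j$, then $a_j(b)\geq1$, so $b$ lies in the interior of the support of $a_j$. Near $I_j$, the slices equal $\lambda_b+dH^j$, and $\tilde\varphi_b=\varphi^j_b$ is a Lyapunov function for them.

Thus the proposition gives a family of Lyapunov functions on $W\times S$ over $P$. At the start of (i), join these linearly to the product Lyapunov functions over $\partial B$, keeping the forms fixed. Concatenating all of these homotopies proves assertion (1).

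For assertion (2), note that $\varphi^j_b$ is now Morse near the support of $a_j$ for every $j$, including $j=0$. Choose the functions $a_j:[0,1]\to[0,2]$ to have $1$ as a regular value. By Remark~\ref{rem crit} and Section~\ref{s gates}, the Lyapunov functions along the resulting path are Morse apart from finitely many births and deaths.
\end{proof}

\begin{remark}
The proof never uses a global trivialization of the family. It applies equally to a smooth bundle of Liouville domains over $B$. Thus if the fibers are Liouville homotopic to Weinstein domains, the fiberwise product with $S$ can be deformed to carry a fiberwise Lyapunov function, whose critical points are all nondegenerate or of birth--death type.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor spaces}]
The map is surjective on components by the definition of $\Liou$. A relative homotopy class in degree $d\geq1$ is represented at some finite stage $k$. It is given by a family of Liouville structures on $W\times S^{\times k}$ over the $d$-disk, with Lyapunov functions over the boundary sphere. Apply Theorem~\ref{thm families} with $B$ the $d$-disk. It shows that this class becomes trivial at stage $k+1$.
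\end{proof}

\begin{thebibliography}{99}

\bibitem{AGEN}
D. \'Alvarez-Gavela, Y. Eliashberg, and D. Nadler, Positive arborealization of polarized Weinstein manifolds, arXiv:2011.08962.

\bibitem{BC}
J. Breen and A. Christian, Torus bundle Liouville domains are stably Weinstein, arXiv:2109.07615.

\bibitem{CE}
K. Cieliebak and Y. Eliashberg, {\sl From Stein to Weinstein and back: symplectic geometry of affine complex manifolds}, Colloquium Publications 59, Amer. Math. Soc. (2012).

\bibitem{C}
S. Courte, Contact manifolds with symplectomorphic symplectizations, Geom. Topol. 18 (2014), 1--15.

\bibitem{E}
Y. Eliashberg, Weinstein manifolds revisited, arXiv:1707.03442.

\bibitem{EOY}
Y. Eliashberg, N. Ogawa, and T. Yoshiyasu, Stabilized convex symplectic manifolds are Weinstein, arXiv:2003.12251.

\bibitem{HH}
K. Honda and Y. Huang, Convex hypersurface theory in contact topology, arXiv:1907.06025.

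\bibitem{H}
Y. Huang, A dynamical construction of Liouville domains, arXiv:1910.14132.

\bibitem{KS}
K. W. Kwun and R. H. Szczarba, Product and sum theorems for Whitehead torsion, Ann. of Math. 82 (1965), 183--190.

\bibitem{LST}
O. Lazarev, Z. Sylvan, and H. L. Tanaka, The infinity-category of stabilized Liouville sectors, arXiv:2110.11754.

\bibitem{M}
M. Mather, Counting homotopy types of manifolds, Topology 4 (1965), 93--94.

\bibitem{N}
D. Nadler, Arboreal singularities, Geom. Topol. 21 (2017), 1231--1274.

\bibitem{Nexp}
D. Nadler, Non-characteristic expansions of Legendrian singularities, arXiv:1507.01513.

\bibitem{St}
L. Starkston, Arboreal singularities in Weinstein skeleta, Selecta Math. 24 (2018), 4105--4140.

\end{thebibliography}

\end{document}
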